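# The diameter of a Weil–Petersson random hyperbolic surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Weil–Petersson random closed hyperbolic surface of genus $g$ has diameter $\log g+\log\log g+O(1)$ in probability. The previously known bounds were $\log g$ from below and $(2+o(1))\log g$ from above. The proof combines the $L^2$ method of Lubetzky and Peres for Ramanujan graphs with a switching argument on moduli space, in which one twists by half a turn along about $\log g$ long simple geodesics.

## 1. Introduction

Let $\mathbb P_g$ be the Weil–Petersson probability measure on the moduli space $\mathcal M_g$ of closed hyperbolic surfaces of genus $g$. An event holds *with high probability* (whp) if its probability tends to $1$ as $g\to\infty$.

**Previous results.** Mirzakhani [Mi] proved that $\operatorname{diam}X=O(\log g)$ whp. Wu and Xue [WX] obtained $(4+\varepsilon)\log g$ by combining their spectral gap $\frac3{16}-\varepsilon$ with an inequality of Magee. With the optimal gap $\frac14-o(1)$ of Anantharaman and Monk [AM], sharpened by Hide, Macera and Thomas [HMT], the same inequality gives $(2+o(1))\log g$. It can give nothing better, since that gap is optimal. From below, only the bound $\log g+O(1)$ valid for all surfaces [Ba] was known. So even the leading constant was open.

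The leading constant is known in some combinatorial models. It is $2$ for random Belyi surfaces [BCP2]. Random gluings of pants, and random covers of suitably chosen surfaces, can achieve $1+o(1)$ [BCP1, CL]. The smallest diameter known to occur in every genus is $\log g+25\log\log g+O(1)$, due to Mathien and Petri [MP].

**New results.** We determine the first two terms for the Weil–Petersson model.

**Theorem.** *There is an absolute constant $C$ such that, with high probability,*
$$\log g+\log\log g-C\ \le\ \operatorname{diam}X\ \le\ \log g+\log\log g+2\log^+\frac1{\operatorname{sys}X}+C .$$

Since $\mathbb P_g(\operatorname{sys}X<s)=O(s^2)$, the random variables $\operatorname{diam}X-\log g-\log\log g$ are tight. This is the analogue of the theorem of Bollobás and Fernandez de la Vega on random regular graphs [BF]. Choosing a surface whose systole is bounded below, we also lower the constant $25$ of [MP] to $1$.

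**Corollary.** $\min_{X\in\mathcal M_g}\operatorname{diam}X\le\log g+\log\log g+O(1)$.

**Method.** Lubetzky and Peres [LP] showed that an optimal spectral gap gives sharp metric information if the $L^2$ estimate is applied to the nonbacktracking walk instead of the simple random walk. Golubev and Kamber [GK] transferred this idea to surfaces. It shows that *most* pairs of points are at distance about $\log g$. We use it, in Lemma 3, to show that *every* ball grows at the maximal rate.

In a random graph, two sets of size $C\sqrt{n\log n}$ are then joined by exposing random edges. The Weil–Petersson measure has no known exposure process of this kind. We use instead a version of the switching method for random graphs (see [MW]). Cutting along a simple closed geodesic and regluing with a half turn preserves Weil–Petersson volume. If the geodesic visits two distant balls at antipodal times, this operation joins the balls. If it crosses a short path, the operation destroys that path. Counting such operations forwards and backwards gives both bounds.

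We construct the geodesics by mixing, in the manner of Margulis. Dozier and Sapir [DS] used mixing in this way on expander surfaces.

## 2. Notation and quoted results

Throughout, $g$ is large, $C,c>0$ are absolute constants that may change from line to line, and
$$L=\log g,\qquad W=\sqrt L,\qquad R=L/100,\qquad T=20L .$$
Let $X=\Gamma\backslash\mathbb H$. We write $|U|$ for the area of $U$, and $U^{+s}$ for its $s$-neighbourhood. Put $A=|X|=4\pi(g-1)$. A disc of radius $t$ in $\mathbb H$ has area $b(t)=2\pi(\cosh t-1)\le\pi e^t$.

The geodesic flow is $\phi_t$, and $\mu$ is Liouville measure on $T^1X$, normalised to have mass $A$. An *arc* is a geodesic segment parametrised by arclength, not necessarily simple. Homotopies of paths fix endpoints. All sets that we use are Borel or projections of Borel sets, and so are measurable.

Apart from standard hyperbolic geometry and spectral theory [Bu], we use four results.

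**(I1)** [HMT, Theorem 1.1] Whp, $\lambda_1(X)\ge\frac14-O(g^{-c})$.

**(I2)** [Mi] The expected number of simple closed geodesics with length in an interval $I$ is at most $C\int_I\ell e^\ell\,d\ell$. This follows from Mirzakhani's integration formula and her bounds
$$V_{g,n}(\ell_1,\dots,\ell_n)\le e^{\sum\ell_i/2}V_{g,n},\qquad V_{g-1,2}+\sum_iV_{i,1}V_{g-i,1}\le CV_g .$$

**(I3)** [Wo] In any Fenchel–Nielsen coordinates, the Weil–Petersson volume form is $\prod d\ell_i\,d\tau_i$.

**(I4)** [Ra, CHH] If $\lambda_1(X)\ge\frac15$, then for functions $f,f'$ on $T^1X$ and $t\ge0$,
$$\Big|\int f\cdot(f'\circ\phi_t)\,d\mu-\frac1A\int f\,d\mu\int f'\,d\mu\Big|\le Ce^{-t/5}\|f\|_*\|f'\|_* .$$
Here $\|f\|_*=\|f\|_2+\|\partial f\|_2$, where $\partial$ is the derivative along the circle fibres.

The constant in (I4) is absolute. Indeed, $\lambda_1>\frac3{16}$ makes $L^2_0(\Gamma\backslash \mathrm{PSL}_2\mathbb R)$ an almost $L^4$ representation. By [CHH], matrix coefficients of unit rotation eigenvectors are then at most $C(1+t)^{1/2}e^{-t/4}$, and one sums over Fourier modes by Cauchy–Schwarz.

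Call $h\in\Gamma$ *simple* if its conjugacy class is represented by an essential simple closed curve. Put
$$J(t)=\int_X\#\{h\text{ simple}:d(\tilde z,h\tilde z)\le t\}\,dz .$$
We use two classes of surfaces.

- $X$ is **fair** if $\lambda_1(X)\ge\frac15$ and $\operatorname{sys}X\ge1/L$.
- $X$ is **good** if $\lambda_1(X)\ge\frac14-L^{-2}$, $\operatorname{sys}X\ge1/L$, and $J(t)\le L^4e^t$ for $0\le t\le2L$.

**Lemma 1.** *Whp, $X$ is good.*

*Proof.* The first two conditions follow from (I1) and (I2).

If $h$ has translation length $\ell$ and $z$ is at distance $\rho$ from its axis, then $\sinh(d(z,hz)/2)=\cosh\rho\,\sinh(\ell/2)$. By unfolding, an oriented simple closed geodesic of length $\ell\le t$ therefore contributes at most
$$2\ell\,\frac{\sinh(t/2)}{\sinh(\ell/2)}\le C(1+\ell)e^{(t-\ell)/2}$$
to $J(t)$. So (I2) gives $\mathbb E J(t)\le C(1+t)^2e^t$. Apply Markov's inequality to $\sum_{n\le2L+1}e^{1-n}J(n)$, whose mean is $O(L^3)$. ∎

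Let $\Theta=\{z:\operatorname{inj}(z)<R\}$, and call $p\in X$ a **site** if $\operatorname{inj}(p)\ge16R$. A shortest essential loop at a point is simple, so $|\{\operatorname{inj}<s\}|\le J(2s)$. The injectivity radius is $1$-Lipschitz. Hence on a good surface
$$|\Theta^{+2}|\le CL^4e^{2R},\qquad |\{\text{non-sites}\}|\le g^{1/3},\qquad d(p,\Theta)\ge15R\ \text{ for every site }p. \tag{1}$$

## 3. Counting arcs

Let $N_t(u,z)$ be the number of arcs from $u$ to $z$ of length at most $t$, and let $K_t=e^{-t}N_t$. These kernels are symmetric.

For every $x$,
$$|B(x,1)|\ge\tfrac16\min(1,\operatorname{sys}X). \tag{2}$$
To see this, put $s=\min(1,\operatorname{sys}X)$. Along a minimising segment of length $\frac12$ from $x$, one can centre at least $1/s$ disjoint embedded discs of radius $s/4$.

**Lemma 2.** *Let $X$ be fair, let $t\ge0$, and let $f,f'\ge0$ be functions on $X$. Then*
$$\int K_t(u,z)\,dz\le\pi, \tag{3}$$
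$$\iint f(u)K_t(u,z)f'(z)\,du\,dz\le C\big(g^{-1}\|f\|_1\|f'\|_1+e^{-t/5}\|f\|_2\|f'\|_2\big), \tag{4}$$
$$K_t(u,z)\le C(g^{-1}+Le^{-t/5}). \tag{5}$$
*In particular, $K_t\le C/g$ for $t\ge6L$.*

*Proof.* We have $\int N_t(u,z)\,dz=b(t)$, which gives (3). In polar coordinates,
$$\iint fN_tf'=\int_0^t2\pi\sinh s\int f\cdot(f'\circ\phi_s)\,d\mu\,ds,$$
so (I4) gives (4). For (5), note that $N_t(u,z)\le N_{t+2}(u',z')$ for $u'\in B(u,1)$ and $z'\in B(z,1)$. Apply (4) to the indicators of these two balls and use (2). ∎

The next lemma is the Lubetzky–Peres estimate in the form we need. Part (a) corresponds to their $L^2$ bound for the nonbacktracking walk. In part (b) we avoid the polynomial loss by using the wave propagator. This is the analogue of the Chebyshev polynomials of the first kind used in [LPS].

**Lemma 3.** *Let $X$ be good, $x\in X$ and $0\le t\le L$. Then*

(a) $\|K_t(x,\cdot)\|_2\le CL^2e^{-t/2}$;

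(b) $|B(x,t+1)|\ge\min\big(A/2,\ e^t|B(x,1)|/64\big)$.

*Proof.* Let $B=B(x,1)$. Every nonzero eigenvalue has the form $\frac14+s^2$, where $s$ is real, or imaginary with $|s|\le1/L$. So $|\cos(su)|\le2$ for $0\le u\le L+1$.

(a) The operator with kernel $N_{t+1}$ acts on the corresponding eigenspace by the Selberg transform
$$4\sqrt2\int_0^{t+1}\cos(su)\sqrt{\cosh(t+1)-\cosh u}\,du=O(Le^{t/2}).$$
It acts on constants by $b(t+1)$. Since $N_t(x,\cdot)\le|B|^{-1}\int_BN_{t+1}(u,\cdot)\,du$, we get
$$\|N_t(x,\cdot)\|_2\le b(t+1)A^{-1/2}+CLe^{t/2}|B|^{-1/2}\le CL^2e^{t/2}.$$

(b) Let $f=\cos\big(t\sqrt{\Delta-1/4}\big)\mathbf 1_B$, and let $\bar f$ be its mean. By finite propagation speed, $f$ is supported in the closure of $B'=B(x,t+1)$. Moreover $\int f=\cosh(t/2)|B|$ and $\|f-\bar f\|_2\le2|B|^{1/2}$. If $|B'|\le A/2$, then
$$\tfrac12\cosh(t/2)|B|\le\int_{B'}(f-\bar f)\le2|B'|^{1/2}|B|^{1/2}.$$
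This gives (b). ∎

## 4. Half twists

A *$k$-curve* is an ordered tuple $\gamma=(\gamma_1,\dots,\gamma_k)$ of pairwise disjoint oriented simple closed geodesics. We write $\ell_i$ for their lengths, and we also write $\gamma$ for their union.

Cutting $X$ along $\gamma$ gives a compact surface $Y$. Its boundary consists of a left copy $\gamma_i^+$ and a right copy $\gamma_i^-$ of each $\gamma_i$. Let $X^\gamma$ be the surface obtained by gluing
$$\gamma_i^+(t)\sim\gamma_i^-(t+\ell_i/2).$$
It has genus $g$ and again carries a $k$-curve $\gamma$. We identify $X\setminus\gamma$ with $X^\gamma\setminus\gamma$.

**Lemma 4.** *For every measurable isometry-invariant function $F\ge0$ of a surface with a $k$-curve,*
$$\mathbb E\sum_\gamma F(X^\gamma,\gamma)=\mathbb E\sum_\gamma F(X,\gamma).$$

*Proof.* Split the sums into mapping class group orbits. For the orbit of a topological $k$-curve $\gamma_0$, both sides unfold to integrals over $\mathcal T_g/\operatorname{Stab}(\gamma_0)$, where $\mathcal T_g$ is Teichmüller space. Complete $\gamma_0$ to a pants decomposition. The two integrands differ by the map $\tau_i\mapsto\tau_i+\ell_i/2$, $i\le k$. This map commutes with $\operatorname{Stab}(\gamma_0)$, and it preserves volume by (I3). ∎

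Call a $k$-curve **wide** if any two distinct lines in its preimage in $\mathbb H$ are at distance at least $2W$. Its $W$-neighbourhood then consists of $k$ disjoint embedded collars, both in $X$ and in $X^\gamma$.

**Lemma 5.** *If $X$ is good and $\gamma$ is wide, then $X^\gamma$ is fair.*

*Proof.* A closed geodesic of $X^\gamma$ either crosses a collar, and so has length at least $2W$, or is also a closed geodesic of $X$. Hence $\operatorname{sys}X^\gamma\ge1/L$.

Let $\psi=\frac\pi2\min(1,d(\cdot,\gamma)/W)$. For smooth $f$ on $X^\gamma$, put $f_1=f\sin\psi$ and $f_2=f\cos\psi$. The standard localisation identity reads
$$\int|\nabla f|^2=\int|\nabla f_1|^2+\int|\nabla f_2|^2-\int|\nabla\psi|^2f^2 .$$
The function $f_2$ is supported in the collars. These embed in complete hyperbolic cylinders, whose spectrum starts at $\frac14$. Thus $\int|\nabla f_2|^2\ge\frac14\int f_2^2$.

The function $f_1$ vanishes on $\gamma$, so it is also a Lipschitz function on $X$. If $\int f_1=0$, then $\int|\nabla f_1|^2\ge\lambda_1(X)\int f_1^2$. This is one linear condition on $f$, so the min–max principle gives
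$$\lambda_1(X^\gamma)\ge\tfrac14-L^{-2}-\frac{\pi^2}{4W^2}\ge\tfrac15 .$$
∎

## 5. Random closed geodesics through prescribed sites

In this section $X$ is good. Let $v,v'$ be unit vectors based at sites $p,q$. Let $\mathcal A(v,v')$ be the set of arcs from $p$ to $q$ whose length is within $\varepsilon$ of $T$, and whose initial and final tangent vectors make angles at most $\varepsilon$ with $v$ and $v'$.

For $\alpha\in\mathcal A(v,v')$ and $\beta\in\mathcal A(v',v)$, the loop $\alpha\beta$ consists of two long segments with bends of at most $2\varepsilon$. By the closing lemma it is $O(\varepsilon)$-close to a closed geodesic $\gamma(\alpha,\beta)$. Put $\delta=1/100$. We fix the absolute constant $\varepsilon<\delta$ so small that this geodesic has a parametrisation $\gamma:\mathbb R/\ell\mathbb Z\to X$ with the following properties.

- We have $|\ell-2T|\le\delta$, and $\dot\gamma(0),\dot\gamma(\ell/2)$ are within $\delta$ of $v,v'$.
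- A free homotopy with tracks of length at most $\delta$ carries $\alpha$ to $\gamma|_{[0,\ell/2]}$ and $\beta$ to $\gamma|_{[\ell/2,\ell]}$. It changes arclength parameters by at most $\delta$.

**Lemma 6.** $\#\mathcal A(v,v')\ge ce^T/g$.

*Proof.* Take a sufficiently small absolute constant $\varepsilon'>0$. Apply (I4) at time $T$ to bump functions supported within $\varepsilon'$ of $v$ and of $v'$. Their norms are bounded by absolute constants because $p,q$ are sites. Since $e^{-T/5}=g^{-4}$, the set of vectors $u$ within $\varepsilon'$ of $v$, with $\phi_Tu$ within $\varepsilon'$ of $v'$, has measure at least $c/g$.

Sliding the ends of such a trajectory to $p$ and $q$ produces an element of $\mathcal A(v,v')$. The vectors producing a given element have measure at most $Ce^{-T}$, because a unit disc in $\mathbb H$ at distance $T+O(1)$ subtends an angle $O(e^{-T})$. ∎

For $U\subset X$ and $a\ge0$, define
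$$\Phi_a(p,U)=\sum_{j=\lfloor a\rfloor}^{\lfloor T\rfloor}\int_{U^{+1}}K_{j+2}(p,z)\,dz .$$

**Lemma 7.** *Let $\alpha$ be uniform in $\mathcal A(v,v')$. The probability that $\alpha(t)\in U$ for some $t\in[a,\ell(\alpha)/2]$ is at most $CL\,\Phi_a(p,U)$. If $U\cap\Theta=\emptyset$, it is at most $C\Phi_a(p,U)$. The same bounds hold from the other end of $\alpha$, with $q$ in place of $p$.*

*Proof.* Suppose $\alpha(t)\in U$ with $j\le t<j+1$ and $t\le\ell(\alpha)/2$. For each $z\in B(\alpha(t),1)$, the arc $\alpha$ is homotopic to an arc from $p$ to $z$ of length at most $j+2$, followed by an arc from $z$ to $q$ of length at most $T-j+2$. These two arcs determine $\alpha$. So, with $\kappa=\inf_{u\in U}|B(u,1)|$, the number of such $\alpha$ is at most
$$\kappa^{-1}\int_{U^{+1}}N_{j+2}(p,z)N_{T-j+2}(z,q)\,dz\le\frac{Ce^T}{\kappa g}\int_{U^{+1}}K_{j+2}(p,z)\,dz .$$
Here we used (5) and $T-j+2\ge6L$. Now sum over $j$ and use Lemma 6. We always have $\kappa\ge1/(6L)$, and $\kappa\ge1$ if $U\cap\Theta=\emptyset$. Reversing the arcs gives the last statement. ∎

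Together with (5), Lemma 7 gives
$$\Pr(\alpha\text{ meets }U\text{ at arclength}\ge a\text{ from both ends})\le CL^2|U^{+1}|\,(g^{-1}+e^{-a/5}). \tag{6}$$

**Lemma 8.** *Let $k\le L$. Let $v_i,v_i'$ $(i\le k)$ be unit vectors at sites $p_i,q_i$, and suppose these $2k$ sites are pairwise at distance at least $R$. Choose $\alpha_i\in\mathcal A(v_i,v_i')$ and $\beta_i\in\mathcal A(v_i',v_i)$ uniformly and independently. With probability at least $1-g^{-1/2000}$, all these arcs avoid $\Theta^{+1}$, and the geodesics $\gamma_i=\gamma(\alpha_i,\beta_i)$ form a wide $k$-curve.*

*Proof.* We exclude three events.

*(i) Some arc meets $\Theta^{+1}$.* By (1), and (6) with $a=15R-1$, this has probability at most $L^Ce^{-R}$.

*(ii) A point of one arc, at arclength at least $R/3$ from its ends, is within $3W$ of another arc.* Condition on the second arc. Its $(3W+1)$-neighbourhood has area at most $CLe^{3W}$. By (6), the probability is at most $L^Ce^{3W-R/15}$.

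*(iii) Some arc $\alpha$ has $d(\alpha(s),\alpha(t))<3W$ with $t-s\ge R/3$.* Say $\alpha$ runs from $p$ to $q$. Fix the integers $n=\lfloor s\rfloor$ and $j=\lfloor t-s\rfloor$, and put
$$t_1=n+4W,\qquad t_2=j+4W,\qquad t_3=T-n-j+4W.$$
For every $z\in B(\alpha(s),1)$, the arc $\alpha$ is homotopic to a concatenation of arcs $p\to z\to z\to q$ of lengths at most $t_1,t_2,t_3$. As in Lemma 7, the probability for this pair $(n,j)$ is at most
$$CLg\,e^{12W}\int K_{t_1}(p,z)K_{t_2}(z,z)K_{t_3}(z,q)\,dz .$$
The integral vanishes unless $t_1+t_3\ge d(p,q)\ge R$. By symmetry, assume $t_1\ge t_3$. Then $t_1,t_2\ge R/3$, and the larger of the two is at least $T/3>6L$. Apply (5) to the first two factors and (3) to the third. The integral is at most $CLg^{-1}e^{-R/15}$. So (iii) has probability at most $L^Ce^{12W-R/15}$.

The three probabilities sum to at most $g^{-1/1500+o(1)}$. Suppose that none of the events occurs, and that $d(\gamma_i(s),\gamma_j(t))<2W$. The corresponding points of the arcs are within $3W$ of each other.

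If they lie on the same arc, their parameters differ by less than $R/3$. Otherwise each is within $R/3$ of an end of its arc. Those two ends are less than $R$ apart, so they are the same site. In both cases $i=j$, and $s,t$ are at distance less than $R$ in $\mathbb R/\ell_i\mathbb Z$.

Finally, let $\tilde\gamma_i:\mathbb R\to\mathbb H$ be a lift, and let $h_0\in\Gamma$ translate it by $\ell_i$. Suppose $d(\tilde\gamma_i(s),h\tilde\gamma_i(t))<2W$. After multiplying $h$ on the right by a power of $h_0$, we may assume $|s-t|<R$. Then $h$ moves $\tilde\gamma_i(t)$ by less than $R+2W<2R$. Since $\gamma_i$ avoids $\Theta$, this forces $h=1$. So each $\gamma_i$ is simple, and the tuple is wide. ∎

**Lemma 9.** *Suppose that the geodesics $\gamma_i=\gamma(\alpha_i,\beta_i)$ form a wide $k$-curve.*

(a) *The oriented, unparametrised curve $\gamma_i$ and the points $p_i,q_i$ determine $\alpha_i$ and $\beta_i$. Also, $\gamma_i$ and $p_i$ determine $q_i$ to within distance $1$.*

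(b) *Let $\sigma$ be an arc of length $s\ge1$ that ends at $p_i$, perpendicular to $v_i$, and arrives from the left. Suppose that $\sigma$ avoids $\gamma$ outside its last $W/2$ units of length. Then its initial point is joined to $\gamma_i^+(0)$ by a path in $Y$ of length less than $s+1$. The same holds from the right with $\gamma_i^-(0)$, and at $q_i$ with $v_i'$ and $\gamma_i^\pm(\ell_i/2)$.*

*Proof.* (a) Project $p_i$ and $q_i$ to the core of the collar. Up to homotopy, $\alpha_i$ goes from $p_i$ to its projection, forwards along $\gamma_i$ to the projection of $q_i$, and then to $q_i$. The arc $\beta_i$ is recovered in the same way. The two projections are antipodal on $\gamma_i$ up to an error $2\delta$.

(b) Lift the last part of $\sigma$ to $\mathbb H$. It can meet only the lift of $\gamma_i$ that passes within $\delta$ of its endpoint. It is almost perpendicular to that lift, so it can cross only in its last $1/10$ unit of length. Stop $\sigma$ at distance $1/5$ from its end, where it lies to the left of $\gamma_i$, and go straight to $\gamma_i(0)$. ∎

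## 6. The upper bound

Put $k=\lfloor L/4000\rfloor$ and $V=M\sqrt{gL}$, where the absolute constant $M$ is chosen at the end of the section. The constants $C,c$ below do not depend on $M$.

Let $X$ be good. For $x\in X$, let $r_x$ be the least integer with $|B(x,r_x)|\ge V$. Lemma 3(b) and (2) give
$$\log(V/\pi)\le r_x\le\log V+\log^+(1/\operatorname{sys}X)+C\le L. \tag{7}$$
By volume comparison, $|B(x,s)|/b(s)$ is nonincreasing in $s$. Hence $|B(x,r_x+6)|\le CV$.

Let $S_x$ be the set of sites $p$ with $r_x\le d(x,p)<r_x+1$. Apply the Poincaré inequality to the function that equals $1$ on $B(x,r_x)$ and decreases linearly to $0$ across this shell. It shows that the shell has area at least $\lambda_1V(1-CV/A)\ge V/5$. By (1), $|S_x|\ge V/6$.

For $x,y\in X$, put $U=B(x,r_x+5)\cup B(y,r_y+5)$. By (4), the average of $\Phi_a(p,U)$ over $p\in S_x$, or over $p\in S_y$, is at most
$$C(LV/g+e^{-a/5}). \tag{8}$$

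Below we fix a large absolute constant $a$, independent of $M$. Let $\mathcal B$ be the set of good surfaces containing points $x,y$ with
$$d(x,y)>r_x+r_y+a+10. \tag{9}$$
By (7) and Lemma 1, the upper bound in the Theorem follows once we show $\mathbb P_g(\mathcal B)\to0$.

Call a $k$-curve $\gamma$ on a surface $X'$ **anchored** if $X'$ is fair, all $\ell_i\le2T+1$, and there are points $x,y\in X'$ and integers $0\le r,r'\le L$ such that:

- **(A1)** every $\gamma_i$ meets $B(x,r+2)\cap B(y,r'+2)$;
- **(A2)** the set $B(x,r+4)\cap B(y,r'+4)$ can be covered by $2k$ balls of radius $2a+8$.

### Step 1. Each $X\in\mathcal B$ has many $k$-curves that are anchored in $X^\gamma$

Fix $x,y$ as in (9). Independently for each $i\le k$, make the following choices.

- Choose $p_i\in S_x$ and $q_i\in S_y$ uniformly. Almost surely, the minimising arcs from $x$ to $p_i$ and from $y$ to $q_i$ are unique.
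- Let $v_i,v_i'$ be the unit vectors at $p_i,q_i$ perpendicular to these arcs, such that the first arc arrives from the left and the second from the right.
- Choose $\alpha_i\in\mathcal A(v_i,v_i')$ and $\beta_i\in\mathcal A(v_i',v_i)$ uniformly, and put $\gamma_i=\gamma(\alpha_i,\beta_i)$.

Let $E_i$ be the event that $\alpha_i$ and $\beta_i$ avoid $U\setminus\Theta$ except within arclength $a$ of their ends. By Lemma 7 and (8), we can fix $a$ so that $\Pr(E_i)\ge\frac12$. The $E_i$ are independent, so they all hold with probability at least $2^{-k}\ge g^{-1/4000}$.

The probability that two of the $2k$ sites are within distance $R$ is at most $Ck^2e^R/V\le g^{-1/4}$. Call the outcome *successful* if all the $E_i$ hold and the conclusion of Lemma 8 holds. The probability of success is at least $2^{-k-1}$.

Consider a successful outcome. If $\gamma_i(t)$ lies in $B(x,r_x+4)\cup B(y,r_y+4)$, then $t$ is within $a+1$ of $0$ or of $\ell_i/2$. In the second case $d(y,\gamma_i(t))\le r_y+a+3$, so $\gamma_i(t)\notin B(x,r_x+4)$ by (9). The symmetric statement holds in the first case. Thus, in $X$,
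$$\begin{aligned}\gamma_i\cap B(x,r_x+4)&\subset\{\gamma_i(t):|t|\le a+1\},\\ \gamma_i\cap B(y,r_y+4)&\subset\{\gamma_i(\ell_i/2+t):|t|\le a+1\}.\end{aligned} \tag{10}$$
In particular,
$$d(x,\gamma)\ge r_x-a-2,\qquad d(y,\gamma)\ge r_y-a-2. \tag{11}$$

We claim that $\gamma$ is anchored in $X^\gamma$, with $r=r_x$ and $r'=r_y$. The surface $X^\gamma$ is fair by Lemma 5.

*Proof of (A1).* By (11), the minimising arc from $x$ to $p_i$ can meet $\gamma$ only in its last $a+3$ units of length. By Lemma 9(b), $x$ is joined in $Y$ to $\gamma_i^+(0)$ by a path of length less than $r_x+2$. Likewise, $y$ is joined to $\gamma_i^-(\ell_i/2)$ by a path of length less than $r_y+2$. These two boundary points are glued in $X^\gamma$.

*Proof of (A2).* Let $z$ be joined in $X^\gamma$ to $x$ and to $y$ by paths of lengths less than $r_x+4$ and $r_y+4$. By (9), one of these paths meets $\gamma$. Suppose it is the path from $x$; the other case is symmetric. Up to its first hit of $\gamma$, it is also a path in $X$. By (10), it hits at a point $\gamma_i^\pm(t)$ with $|t|\le a+1$. By (11), the rest of the path has length at most $a+6$. So $z$ is within $2a+7$ of one of the $2k$ points $\gamma_i^\pm(0)=\gamma_i^\mp(\ell_i/2)$ of $X^\gamma$. This proves the claim.

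Now fix a $k$-curve $\gamma$ that arises from a successful outcome. By (10), in any outcome producing $\gamma$, each of $p_i$ and $q_i$ lies within $\delta$ of a fixed segment of length $2a+2$. Given these points, Lemma 9(a) determines the arcs. By Lemma 6, $\gamma$ is therefore produced with probability at most $(CV^{-2}g^2e^{-2T})^k$. Consequently, for $X\in\mathcal B$,
$$\#\{\gamma:\gamma\text{ is anchored in }X^\gamma\}\ge\big(cV^2e^{2T}/g^2\big)^k. \tag{12}$$

### Step 2. No surface has many anchored $k$-curves

Let $X'$ be fair. A maximal $1$-separated subset of $X'$ has at most $CgL^2$ points. Given an anchored $k$-curve, choose points $x_0,y_0$ of this subset within distance $1$ of $x,y$. Every $\gamma_i$ meets $B(x_0,r+3)\cap B(y_0,r'+3)$, and this set can be covered by $2k$ balls of radius $2a+8$.

There are at most $g^3$ quadruples $(x_0,y_0,r,r')$. Fix one such cover for each quadruple that occurs. By (5), the number of oriented closed geodesics of length at most $2T+1$ that meet a ball $B(z,2a+8)$ is at most
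$$N_{2T+4a+17}(z,z)\le Ce^{2T}/g.$$
Hence
$$\#\{\gamma:\gamma\text{ is anchored in }X'\}\le g^3\big(Cke^{2T}/g\big)^k. \tag{13}$$

### Step 3. Conclusion

Apply Lemma 4 to the indicator of being anchored. By (12) and (13),
$$\mathbb P_g(\mathcal B)\le g^3\Big(\frac{Ckg}{V^2}\Big)^k\le g^3\Big(\frac C{M^2}\Big)^{\lfloor L/4000\rfloor}.$$
This tends to $0$ if $M$ is a large enough absolute constant. The upper bound is proved. ∎

## 7. The lower bound

Put
$$D=\log(\theta gL),\qquad r=D/2,\qquad w=W/10,$$
where the absolute constant $\theta\in(0,\frac12]$ is chosen at the end. The constants below do not depend on $\theta$. Let $\mathcal D$ be the set of good surfaces of diameter at most $D$. We must show $\mathbb P_g(\mathcal D)\to0$.

We will take a typical pair of points and cut each short arc between them at its midpoint. The first task is to show that these midpoints are well separated.

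A *rival* of an arc $\sigma$, possibly of length zero, is a path with the same endpoints that is not homotopic to $\sigma$ and has length at most $\ell(\sigma)+2R$. If a subarc of $\sigma$ has a rival, then so does $\sigma$.

**Lemma 10.** *Let $X$ be good. Let $E\subset T^1X$ be the set of initial vectors of arcs of length $r$ that have a rival. Then $\mu(E)\le g^{3/5}$.*

*Proof.* Given such an arc, choose a subarc $\sigma$ of minimal length that has a rival. Let $\tau$ be a shortest rival of $\sigma$; it is a geodesic. We check that the essential loop $\sigma\tau^{-1}$ is simple.

- *The arc $\sigma$ is embedded.* Otherwise it contains a closed subarc. Removing a short final piece from that subarc leaves an arc shorter than $\sigma$, and the removed piece, reversed, is a rival of it.
- *The arc $\tau$ has no proper closed subarc.* Suppose $\tau=\tau_1\omega\tau_2$ with $\omega$ such a subarc. Then $\tau_1\tau_2$ is shorter than $\tau$. The path $\tau_1\omega^{-1}\tau_2$ has a corner, so it is homotopic to a path shorter than $\tau$. Both must therefore be homotopic to $\sigma$. This makes the geodesic loop $\omega$ contractible, which is impossible.
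- *The interiors of $\sigma$ and $\tau$ are disjoint.* Otherwise split them at a common point, as $\sigma_1\sigma_2$ and $\tau_1\tau_2$. Homotopic arcs are equal, so at least one $\tau_j$ is a rival of $\sigma_j$. This contradicts minimality.

Let $\xi$ be a lift to $\mathbb H$ of the geodesic ray from a vector in $E$. By the above and the triangle inequality, there is a simple $h\in\Gamma$ with $d(\xi(0),h\xi(s))\le s+2R$ for all $s\in[r,r+1]$. Put $\rho=r+1+2R$. Integrating over the pairs $(\xi(0),\xi(s))$ modulo $\Gamma$ gives
$$ce^r\mu(E)\le\int_X\sum_{h\text{ simple}}|B_{\mathbb H}(\tilde z,\rho)\cap B_{\mathbb H}(h\tilde z,\rho)|\,dz .$$

If $o$ is the midpoint of two points $z,z'\in\mathbb H$ at distance $t$, then
$$2\cosh d(u,o)\cosh(t/2)=\cosh d(u,z)+\cosh d(u,z').$$
So two discs of radius $\rho$ with centres $t$ apart meet in area at most $Ce^{\rho-t/2}$. They are disjoint if $t>2\rho$. Therefore
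$$\mu(E)\le Ce^{\rho-r}\sum_{n\le2\rho+1}e^{-n/2}J(n)\le CL^4e^{r+4R}\le g^{3/5}.$$
∎

Define
$$\Psi_x(p)=\Phi_0\big(p,B(x,r-w+1)\big)+\Phi_W\big(p,B(x,r+w+1)\big).$$
For $x\ne y$, let $\eta_1,\dots,\eta_m$ be all the arcs from $x$ to $y$ of length at most $D$, and let $p_1,\dots,p_m$ be their midpoints. Call $(x,y)$ **generic** if:

- **(P1)** $m\le L$;
- **(P2)** the $p_i$ are sites and are pairwise at distance at least $R$;
- **(P3)** $\sum_i\big(\Psi_x(p_i)+\Psi_y(p_i)\big)\le L^{-2}$.

**Lemma 11.** *On a good surface, the generic pairs have measure at least $A^2/2$.*

*Proof.* Take $x,y$ uniform and independent. The mean of $m$ is $b(D)/A\le L/4$, so (P1) fails with probability at most $\frac14$.

*Condition (P2).* Under the expected counting measure of the $\eta_i$, the initial vector is Liouville distributed and independent of the length. By flow invariance, the same holds for the middle and final vectors. So by (1) and Lemma 10, with probability $1-o(1)$ every $p_i$ is a site and neither half of any $\eta_i$ has a rival. Also $b(D-2R)/A\to0$, so we may assume that every half has length at least $r-R$.

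Suppose that $p_i$ and $p_j$, with $i\ne j$, are joined by a path of length less than $R$. Extend each half of $\eta_j$ to $p_i$ along this path. The two resulting paths have length at most $r+R$. They are not rivals, so they are homotopic to the two halves of $\eta_i$. Then $\eta_j$ is homotopic to $\eta_i$, a contradiction.

*Condition (P3).* Fix $x$. If a lift of $y$ has polar coordinates $(2s,\varphi)$ about $\tilde x$, the midpoint has coordinates $(s,\varphi)$. Since $2\sinh2s=4\cosh s\sinh s$, every function $f\ge0$ satisfies
$$\mathbb E_y\sum_if(p_i)\le\frac{4e^r}A\int N_r(x,p)f(p)\,dp\le L\int K_r(x,p)f(p)\,dp .$$
Take $f=\Psi_x$. Apply (4) to each of its terms, with $K_r(x,\cdot)$ as one function and the indicator of a ball as the other. By (3) and Lemma 3(a),
$$\int K_r(x,p)\Psi_x(p)\,dp\le CLe^{r+w}/g+CL^2\big(e^{-w/2}+e^{w/2-W/5}\big).$$
This decays faster than any power of $L$. The same holds with $x$ and $y$ exchanged. By Markov's inequality, (P3) fails with probability $o(1)$. ∎

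For a surface $X'$, let $\operatorname{Far}(X')=\{(x,y):d(x,y)>D\}$. Say that an $m$-curve $\gamma$ on $X'$ **witnesses** $(x,y)$ if:

- **(W1)** $X'$ is fair, and $\operatorname{Far}(X')$ has measure at most $gL^5$;
- **(W2)** each $\gamma_i$ has length at most $2T+1$ and has a pair of antipodal points, one in $B(x,r+1)$ and the other in $B(y,r+1)$;
- **(W3)** $(x,y)\in\operatorname{Far}(X')$.

### Step 1. Many half twists separate a generic pair

Let $X\in\mathcal D$ and let $(x,y)$ be generic, so that $1\le m\le L$. Let $v_i$ be the unit vector at $p_i$ perpendicular to $\eta_i$, such that $\eta_i$ passes from left to right. Choose $v_i'$ independently and uniformly among unit vectors based at sites, and call its base point $q_i$. Choose the arcs $\alpha_i,\beta_i$ uniformly as before, and put $\gamma_i=\gamma(\alpha_i,\beta_i)$.

We claim that with probability $1-o(1)$ the tuple $\gamma$ is wide and satisfies, in $X$,
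$$d(\{x,y\},\gamma)\ge r-w, \tag{14}$$
$$d(\{x,y\},\gamma_i(t))\le r+w\ \Longrightarrow\ |t|\le W+1\pmod{\ell_i}. \tag{15}$$
By (P2), the $2m$ sites are pairwise at distance at least $R$, except with probability at most $CL^2e^R/g$. So wideness follows from Lemma 8.

For (14) and (15), apply Lemma 7 to each half of each arc. The halves at the points $p_i$ contribute at most $CL\cdot L^{-2}$ to the failure probability, by (P3). The halves at the points $q_i$ contribute at most $CL^3e^{r+w}/g$, by averaging over $q_i$ and using (3). This proves the claim.

We now show that every such $\gamma$ witnesses $(x,y)$ in $X^\gamma$.

*Proof of (W1).* The surface $X^\gamma$ is fair by Lemma 5. If $(u,u')\in\operatorname{Far}(X^\gamma)$ and $u,u'\notin\gamma$, then a minimising arc from $u$ to $u'$ in $X$ meets $\gamma$, because $\operatorname{diam}X\le D$. Cover $\gamma$ by $CL^2$ unit balls in $X$. The centre $z$ of one of them satisfies $d(u,z)+d(z,u')\le D+2$. For each $z$, these pairs have measure at most
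$$\sum_{0\le j\le D+2}\pi e^{j+1}\cdot\pi e^{D+2-j}\le CLe^D.$$
The total is at most $CgL^4$.

*Proof of (W2).* By (14), Lemma 9(b) applies to both halves of $\eta_i$. So $x$ is joined to $\gamma_i^+(0)$, and $y$ to $\gamma_i^-(0)$, by paths in $Y$ of length less than $r+1$. These two points are antipodal on $\gamma_i$ in $X^\gamma$.

*Proof of (W3).* First, no path in $Y$ from $x$ to $y$ has length at most $D$. Its image in $X$ would be homotopic to some $\eta_i$. But $\eta_i$ crosses $\gamma_i$ transversally, so a lift of $\gamma_i$ separates the endpoints of a lift of $\eta_i$. A path coming from $Y$ cannot cross that line.

Suppose now that a path in $X^\gamma$ from $x$ to $y$ has length at most $D$. By the previous paragraph, it meets $\gamma$. Split it as $\sigma_1\sigma_2\sigma_3$ at its first and last hits of $\gamma$. By (14), $\sigma_1$ and $\sigma_3$ have length at least $r-w$. Hence they have length at most $r+w$, and $\sigma_2$ has length at most $2w<W$. So $\sigma_2$ stays in the collar of a single $\gamma_i$, and its projection to $\gamma_i$ is no longer than $\sigma_2$.

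By (15), as paths in $Y$, $\sigma_1$ ends and $\sigma_3$ starts at points of the form $\gamma_i^\pm(t)$ with $|t|\le W+1$. There are two cases.

- If the signs differ, these points are at least $\ell_i/2-2W-2>2w$ apart along $\gamma_i$ in $X^\gamma$. This is impossible.
- If the signs agree, replace $\sigma_2$ by its projection, drawn on that boundary component of $Y$. This gives a path in $Y$ from $x$ to $y$ of length at most $D$, which is also impossible.

This proves (W3).

By Lemmas 6 and 9(a), a given wide $m$-curve is produced with probability at most $(Cg^{-1}\cdot g^2e^{-2T})^m$. Different orderings of $\eta_1,\dots,\eta_m$ produce different ordered tuples, because each $p_i$ lies in only one collar. So there is an absolute constant $C_1$ such that, for $X\in\mathcal D$ and generic $(x,y)$ with $N_D(x,y)=m$,
$$\#\{m\text{-curves }\gamma\text{ that witness }(x,y)\text{ in }X^\gamma\}\ge m!\,\Big(\frac{e^{2T}}{C_1g}\Big)^m. \tag{16}$$

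### Step 2. No pair has many witnesses

Let $X'$ be fair and let $x,y\in X'$. Each of $B(x,r+1)$ and $B(y,r+1)$ is covered by $Ce^r$ unit balls. A closed geodesic as in (W2) is freely homotopic to a concatenation of two arcs of length at most $T+3$ between two of the centres. By (5), the number of such geodesics is at most $Ce^{2r}e^{2T}/g^2$. Since $e^{2r}=\theta gL$, there is an absolute constant $C_2$ with
$$\#\{m\text{-curves that witness }(x,y)\text{ in }X'\}\le\big(C_2\theta Le^{2T}/g\big)^m. \tag{17}$$

### Step 3. Conclusion

For an $m$-curve $\gamma$ on $X'$, define
$$F_m(X',\gamma)=\frac1{m!}\Big(\frac{C_1g}{e^{2T}}\Big)^m\cdot\text{measure}\{(x,y):\gamma\text{ witnesses }(x,y)\text{ in }X'\}.$$
By Lemma 11 and (16), every $X\in\mathcal D$ satisfies
$$\sum_{m\ge1}\sum_\gamma F_m(X^\gamma,\gamma)\ge A^2/2.$$
By (W1), (W3) and (17), every surface $X'$ satisfies
$$\sum_{m\ge1}\sum_\gamma F_m(X',\gamma)\le gL^5\sum_{m\ge1}\frac{(C_1C_2\theta L)^m}{m!}\le L^5g^{1+C_1C_2\theta}.$$
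Lemma 4 now gives
$$\mathbb P_g(\mathcal D)\le CL^5g^{-1+C_1C_2\theta}.$$
This tends to $0$ for $\theta=\min\big(\frac12,\frac1{2C_1C_2}\big)$. By Lemma 1, whp
$$\operatorname{diam}X>\log g+\log\log g+\log\theta.$$
This completes the proof of the Theorem. ∎
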